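\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[The fractional Payne--P\'olya--Weinberger problem]
{The Payne--P\'olya--Weinberger problem for fractional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the largest possible ratio $\lambda_2/\lambda_1$ of the first two Dirichlet eigenvalues of $\Delta^{\alpha/2}+q$, $q\le0$, on bounded open sets in $\R^d$, $d\ge2$. For $\alpha=2$ it is attained by the ball with $q=0$, by the theorem of Ashbaugh and Benguria. We show that this fails for every $\alpha\in(0,2)$, even for $q=0$ and uniformly convex domains arbitrarily close to the ball. We also prove the sharp inequality which holds instead. Its constant is at most $(d+\alpha)/(d-\alpha)$ and is attained by no bounded open set. Extremal ground states nevertheless exist, and all of them are radial with unbounded support. The proofs use a symmetrization which does not decrease the spectral gap, and boundary estimates for gradients of eigenfunctions in the ball.
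\end{abstract}
\maketitle

\section{Introduction}

Let $\alpha\in(0,2)$, $d\ge2$, let $D\subset\R^d$ be a nonempty bounded open set and let $q\le0$ belong to the Kato class $\mathcal J^\alpha$. We denote by $0<\lambda_1(D,q)<\lambda_2(D,q)\le\dots$ the eigenvalues of the problem
\[
\Delta^{\alpha/2}\varphi+q\varphi=-\lambda\varphi\quad\text{on }D,\qquad \varphi=0\quad\text{on }D^c,
\]
and we write $\lambda_n(D)$ when $q=0$. The \emph{ground state} is the nonnegative first eigenfunction of unit $L^2$ norm. The \emph{Payne--P\'olya--Weinberger problem} is to describe
\[
\Lambda=\Lambda(d,\alpha)=\sup_{D,q}\frac{\lambda_2(D,q)}{\lambda_1(D,q)}
\]
and the configurations which realize it. For the Laplacian it was conjectured in \cite{PPW} that the ball is the best domain. Ashbaugh and Benguria \cite{AB} proved this in all dimensions, also in the presence of a potential $q\le0$.

For $\alpha<2$ the answer is of a different kind, and it is best stated in terms of ground states. Let $\nu(x)=c_{d,\alpha}|x|^{-d-\alpha}$ be the L\'evy kernel of $\Delta^{\alpha/2}$. For $v\ge0$ with $\|v\|_2=1$ put
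\begin{gather*}
\cD_v(\phi)=\frac12\iint|\phi(x)-\phi(y)|^2v(x)v(y)\nu(x-y)\,dx\,dy,\\
\Var_v(\phi)=\int\phi^2v^2-\Big(\int\phi v^2\Big)^2 .
\end{gather*}
The \emph{gap} $\gamma(v)$ is the largest constant such that $\cD_v(\phi)\ge\gamma(v)\Var_v(\phi)$ for all bounded Lipschitz $\phi$. Let
\[
\cS=\{v\in H^{\alpha/2}(\R^d):\ v\ge0,\ \|v\|_2=1,\ -\Delta^{\alpha/2}v\le v\text{ in distributions on }\R^d\}.
\]
This class contains the ground states of all pairs $(D,q)$ scaled so that $\lambda_1=1$. Our main theorem reads as follows.

\begin{theorem}\label{main}
Let $\alpha\in(0,2)$ and $d\ge2$.
\begin{enumerate}
\item[(i)] The gap attains its maximum on $\cS$, and
\[
\Lambda=1+\max_{v\in\cS}\gamma(v)\le\frac{d+\alpha}{d-\alpha}.
\]
Every maximizer is radial about some point and has unbounded support.
\item[(ii)] For every $D$ and $q$ we have $\lambda_2(D,q)<\Lambda\,\lambda_1(D,q)$.
\item[(iii)] $\Lambda$ is the supremum of $\lambda_2(D)/\lambda_1(D)$ over smooth bounded connected $D$. It is also the supremum of the ratio over balls with smooth radial potentials $q\le0$.
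\item[(iv)] If $\lambda_1(D_n,q_n)=1$ and $\lambda_2(D_n,q_n)\to\Lambda$, then along a subsequence suitable translates of the ground states converge in $L^2(\R^d)$ to a maximizer.
\end{enumerate}
\end{theorem}

Thus the extremals are radial, as they are for $\alpha=2$, but they do not come from a ball or from any other bounded domain.

The transfer of classical eigenvalue inequalities to $\Delta^{\alpha/2}$ has been studied extensively, see \cite{BK,CS} and the survey \cite{F}. The upper bounds for $\lambda_2/\lambda_1$ known to us come without extremals. Harrell and Y{\i}ld{\i}r{\i}m Yolcu \cite{HY} obtained $(d+1)/(d-1)$ for $\alpha=1$. For convex $D$, the estimates of Chen and Song \cite{CS} give twice the $\alpha/2$-th power of the Ashbaugh--Benguria constant. Brasco and Parini \cite{BP} showed that another problem, the minimization of $\lambda_2$ at fixed volume, has no solution for $\alpha<2$. To our knowledge it was not known for any $\alpha<2$ whether the ball maximizes the ratio.

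The proof in \cite{AB} rests on rearrangements and on inequalities for Bessel functions. We use neither. We replace a ground state by its quadratic mean over spheres, and show that for a suitable centre the gap does not decrease. The centre is found by Brouwer's theorem, as in Weinberger's argument \cite{W}.

The nearly optimal domains in the proof of (iii) have many small holes. One could therefore still expect the ball to be optimal among convex domains, or at least among its small smooth perturbations. This is false too.

\begin{theorem}\label{convex}
Let $\alpha\in(0,2)$, $d\ge2$ and let $B$ be the unit ball. There are uniformly convex domains $D$ with real analytic boundary, arbitrarily close to $B$ in the $C^\infty$ topology, such that
\[
\frac{\lambda_2(D)}{\lambda_1(D)}>\frac{\lambda_2(B)}{\lambda_1(B)}.
\]
\end{theorem}

The reason lies in the gradients of the first two eigenfunctions of $B$. For $\alpha=2$ the quotient of their radial profiles is increasing, which is a key step in \cite{AB}. For $\alpha<2$ the quotient exceeds its boundary value near the boundary (Proposition \ref{boundary}). We prove this starting from the gradient estimate of Kulczycki \cite[Corollary 6.1]{K}. As in that paper, the cases $\alpha\le1$ and $\alpha>1$ need different arguments. For $\alpha>1$ we use superharmonicity of the ground state, for which see \cite{DFGP}.

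We do not obtain a closed formula for $\Lambda$. We also leave open the uniqueness of the radial maximizer and the shape of the best convex domain.

Section 2 fixes notation and recalls known facts. The symmetrization is developed in Section 3, and Theorem \ref{main} is proved in Section 4. Section 5 gives the gradient estimates in the ball, which are used in Section 6 to prove Theorem \ref{convex}.

\section{Preliminaries}

We write $s=\alpha/2$, $L=-\Delta^{\alpha/2}$, $P_t=e^{-tL}$, $r=|x|$, $\theta=x/|x|$, $B_R=B(0,R)$ and $B=B_1$. Radial functions are identified with their profiles, and $dO$ is the Haar probability measure on the orthogonal group. The letter $c$ denotes positive constants which may vary. The form of $L$ is
\[
\cE(u,v)=\frac12\iint(u(x)-u(y))(v(x)-v(y))\nu(x-y)\,dx\,dy,\qquad\cE(u)=\cE(u,u).
\]
Quadratic expressions in vector-valued functions are summed over components. The numbers $\lambda_n(D,q)$ are the min-max values of $\cE(\psi)-\int q\psi^2$ on $H^s_0(D)$, the closure of $C_c^\infty(D)$ in $H^s=H^s(\R^d)$.

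For bounded Lipschitz $\phi$ we have
\begin{gather}
\cE(\phi v)=\cD_v(\phi)+\cE(v,\phi^2v),\label{gs}\\
|\cD_v(\phi)|\le c\|\phi\|_\infty^{2-\alpha}\Lip(\phi)^\alpha\|v\|_2^2.\label{Dbound}
\end{gather}
The first formula is an identity between the integrands, and the second follows from $2|v(x)v(y)|\le v(x)^2+v(y)^2$. Neither requires $v\ge0$. By \eqref{Dbound}, the quadratic form $v\mapsto\cD_v(\phi)$ is continuous on $L^2$, so $\gamma$ is upper semicontinuous.

A nonnegative unit vector $v\in L^2$ belongs to $\cS$ if and only if
\begin{equation}\label{semi}
v\le e^tP_tv,\qquad t>0.
\end{equation}
Indeed, for $v\in\cS$ and $0\le\psi\in H^s$ the function $e^t\langle v,P_t\psi\rangle$ has a nonnegative derivative. Conversely, dividing $v-P_tv\le(1-e^{-t})v$ by $t\to0$ gives $\cE(v)\le1$ and $Lv\le v$. It follows that $\cS$ is closed in $L^2$ and
\begin{equation}\label{apriori}
\cE(v)\le1,\qquad\|v\|_\infty\le c(d,\alpha),\qquad v\in\cS.
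\end{equation}
If $\lambda_1(D,q)=1$, then the ground state $v$ satisfies \eqref{semi} by the Feynman--Kac formula. Using \eqref{gs} and test functions $\phi v$ with $\int\phi v^2=0$ we get
\begin{equation}\label{easy}
\lambda_2(D,q)\le1+\gamma(v).
\end{equation}

We need the following facts about the unit ball.

(B1) If $Y$ is a homogeneous harmonic polynomial of degree $k$ and $F$ is radial, then $L(YF)=Y\,L^{(d+2k)}F$. Here $L^{(n)}$ is $L$ acting on radial functions in $\R^n$ (Bochner's relation, see \cite{DKK}).

(B2) For $a>-1$ and $t=r^2<1$ we have by \cite[Theorem 1]{D}
\[
L^{(n)}(1-t)_+^a=\frac{4^s\Gamma(a+1)}{\Gamma(a+1-s)}\sum_{j\ge0}\frac{(s-a)_j}{j!}\frac{\Gamma(n/2+s+j)}{\Gamma(n/2+j)}\,t^j .
\]
In particular $M=(1-r^2)^{s-1}1_B$ satisfies $L(YM)=0$ in $B$ for all $Y$ as in (B1).

(B3) Let $u_n(r^2)$ be a positive first eigenfunction of the unit ball of $\R^n$. The second eigenspace of $B\subset\R^d$ is spanned by $x_iu_{d+2}(r^2)$, $1\le i\le d$, see \cite{FFTW} and \cite{DKK}.

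(B4) The first eigenfunction is smooth in $B$ and belongs to $C^s(\R^n)$ \cite{RS1}. The estimate $|\nabla\varphi_1|\le c\varphi_1/(1-r)$ of \cite[Corollary 6.1]{K} then gives $|u_n'(t)|\le c(1-t)^{s-1}$ on $[0,1)$.

(B5) An eigenfunction $\varphi$ of $B$ with eigenvalue $\lambda$ satisfies the Pohozaev identity \cite{RS2}
\[
\alpha\lambda\int_B\varphi^2=\Gamma(1+s)^2\int_{\partial B}\Big(\frac{\varphi}{(1-r)^s}\Big)^2 .
\]

\section{Symmetrization of ground states}

The first lemma is a variant of the well known convexity of kinetic energy as a function of the density, cf. \cite[Theorem 7.13]{LL}.

\begin{lemma}\label{mean}
Let $(v_\omega)$ be a measurable family of nonnegative unit vectors in $L^2$, indexed by a probability space, and let $u=(\int v_\omega^2\,d\omega)^{1/2}$. Then $\cD_u(\phi)\ge\int\cD_{v_\omega}(\phi)\,d\omega$. If all $v_\omega$ belong to $\cS$, so does $u$.
\end{lemma}
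\begin{proof}
The first claim follows from $u(x)u(y)\ge\int v_\omega(x)v_\omega(y)\,d\omega$. The second follows from \eqref{semi} and Minkowski's integral inequality.
\end{proof}

Fix a centred radial Gaussian $G$ with $\|G\|_2=1$. Put $G_n(x)=n^{d/2}G(nx)$ and $v_{[n]}=(v^2*G_n^2)^{1/2}$.

\begin{lemma}\label{smooth}
Let $v\in\cS$. Then $v_{[n]}\in\cS$ is smooth and positive, $v_{[n]}\to v$ in $L^2$, and $\gamma(v_{[n]})\to\gamma(v)$.
\end{lemma}
\begin{proof}
The function $v_{[n]}$ is a quadratic mean of translates of $v$, and also of translates of $G_n$. So it belongs to $\cS$, and it converges because $|v_{[n]}-v|^2\le|v_{[n]}^2-v^2|$. Since $G(x)G(y)\le c\nu(x-y)$, we have $\gamma(G)>0$, and $\gamma(G_n)=n^\alpha\gamma(G)$ by scaling. Let $X,X'$ be independent with densities $v^2,G_n^2$. The variance of $\phi(X+X')$ is at most the sum of its two expected conditional variances. By Lemma \ref{mean},
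\[
\Var_{v_{[n]}}(\phi)\le\big(\gamma(v)^{-1}+\gamma(G_n)^{-1}\big)\cD_{v_{[n]}}(\phi)
\]
when $\gamma(v)>0$. Together with upper semicontinuity this proves the last claim.
\end{proof}

For $a\in\R^d$ we define the radial function
\[
S_av(x)=\Big(\int v(a+Ox)^2\,dO\Big)^{1/2}.
\]

\begin{theorem}\label{sym}
If $v\in\cS$, then $S_av\in\cS$ for every $a$, and $\gamma(S_av)\ge\gamma(v)$ for some $a$.
\end{theorem}
\begin{proof}
The first claim is Lemma \ref{mean}. Put $u_a=S_av$ and $\gamma=\gamma(v)$. Suppose that $\gamma(u_a)<\gamma$ for all $a$. Let $\mathcal G$ be the set of bounded Lipschitz radial $g\ge0$ with $g(0)=0$. For $g\in\mathcal G$ the field $g\theta$ is Lipschitz.

\emph{Step 1: angular decomposition.} For $r\ne\rho$ consider the operator with kernel $\nu(r\theta-\rho\theta')$ on the unit sphere, with normalized measure. Let $\nu_l(r,\rho)$ be its eigenvalue on harmonics of degree $l$. The kernel $\nu$ is a mixture of Gaussians $e^{-t|x|^2}$. For each of them the eigenvalue is the modified Bessel function $I_{l+d/2-1}(2tr\rho)$ times a positive factor independent of $l$. Hence $\nu_0\ge\nu_1\ge\nu_2\ge\dots\ge0$. For radial $u\ge0$, with $\rho=|y|$,
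\begin{equation}\label{sector}
\cD_u(g\theta)=\frac12\iint\Big[\big(g(r)^2+g(\rho)^2\big)\nu_0-2g(r)g(\rho)\nu_1\Big]u(x)u(y)\,dx\,dy.
\end{equation}
This has two consequences. First, since $\nu_1\ge0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{convexg}
\cD_u(g\theta)\le\sum_j\chi_j\cD_u(g_j\theta)\qquad\text{if }g^2=\sum_j\chi_jg_j^2,\quad\chi_j\ge0 .
\end{equation}
Secondly, let a bounded Lipschitz $\phi$ have zero mean on all spheres about $0$, and let $g\in\mathcal G$ be its quadratic mean over these spheres. Since $0\le\nu_l\le\nu_1$ for $l\ge1$,
\begin{equation}\label{higher}
\cD_u(\phi)\ge\cD_u(g\theta),\qquad\int\phi^2u^2=\int g^2u^2 .
\end{equation}

\emph{Step 2: comparison with $v$.} Let $\phi$ be either radial or of the form $g\theta$. Then $|\phi(x)-\phi(y)|$ is invariant under simultaneous rotations, so Lemma \ref{mean} gives
\begin{equation}\label{compare}
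\cD_{u_a}(\phi)\ge\cD_v(\phi(\cdot-a)),\qquad\int|\phi|^2u_a^2=\int|\phi(\cdot-a)|^2v^2 .
\end{equation}
For radial $\phi$ the means agree as well, so $\cD_{u_a}(\phi)\ge\gamma\Var_{u_a}(\phi)$. Radial functions are orthogonal to functions with zero spherical means, both for $\cD_{u_a}$ and for $\Var_{u_a}$. Thus by \eqref{higher} and our assumption, for each $a$ there is $g\in\mathcal G$ with
\begin{equation}\label{bad}
\cD_{u_a}(g\theta)<\gamma\int g^2u_a^2 .
\end{equation}
By \eqref{compare} and the definition of $\gamma$, inequality \eqref{bad} implies
\[
b(a,g):=\int(g\theta)(x-a)\,v(x)^2\,dx\ne0 .
\]

\emph{Step 3: the centre.} We have $\|u_a-u_{a'}\|_2\le\|v(a+\cdot)-v(a'+\cdot)\|_2$. So for fixed $g$, condition \eqref{bad} is open in $a$. Let $g_\infty=\min(r/R,1)$, where $R$ is so large that the left side of \eqref{bad} is at most $\gamma/2$ for all $a$; see \eqref{Dbound}. Then $g_\infty$ satisfies \eqref{bad} for all large $|a|$.

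By compactness there are a finite continuous partition of unity $(\chi_j)$ on $\R^d$ and functions $g_j\in\mathcal G$ with two properties. Each $g_j$ satisfies \eqref{bad} wherever $\chi_j(a)>0$, and $g_a=(\sum_j\chi_j(a)g_j^2)^{1/2}$ equals $g_\infty$ for large $|a|$. By \eqref{convexg}, $g_a$ satisfies \eqref{bad}. Hence $a\mapsto b(a,g_a)$ is a continuous vector field without zeros. But $b(a,g_a)+a/|a|\to0$ as $|a|\to\infty$, which contradicts Brouwer's theorem.
\end{proof}

Symmetrization of a nonradial function makes the inequality $Lv\le v$ strict.

\begin{lemma}\label{strict}
Let $v\in\cS$ be smooth and positive, and let $u=S_0v$. Then for every $R>0$
\[
Lu(x)\le u(x)-\nu(2R)\int_{B_R}(u-v),\qquad x\in B_R .
\]
\end{lemma}
\begin{proof}
Fix $x\in B_R$. Put $e(O)=v(Ox)/u(x)$ and $h(y)=\int e(O)v(Oy)\,dO$. Since $\int e^2\,dO=1$, we have $h\le u$, $h(x)=u(x)$ and $\int_{B_R}h\le\int_{B_R}v$. Also $Lh\le h$. The claim follows from $Lu(x)=Lh(x)-\int(u-h)(y)\nu(x-y)\,dy$.
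\end{proof}

\section{Proof of the main result}

The upper bound combines Hersch's argument \cite{H} with the conformal covariance of $L$, in the manner of Frank and Lieb \cite{FL}.

\begin{lemma}\label{upper}
For $v\in\cS$ we have $\gamma(v)\le2\alpha/(d-\alpha)$.
\end{lemma}
\begin{proof}
Let $p=(d+\alpha)/(d-\alpha)$, $U=(1+r^2)^{(\alpha-d)/2}$ and $\Theta=(2x,1-r^2)/(1+r^2)\in S^d$. It is classical that $LU=AU^p$ for some $A>0$. Put $W=AU^{p-1}$. Differentiating the equation along translations and dilations gives $L(\Theta U)=pW\Theta U$. Hence
\[
\frac12\int|\Theta(x)-\Theta(y)|^2U(y)\nu(x-y)\,dy=\Theta\cdot L(\Theta U)-LU=(p-1)WU .
\]
The Schur test gives $\cD_v(\Theta)\le(p-1)\int Wv^2$. Moreover $\int Wv^2\le\cE(v)$, by \eqref{gs} applied to $U$ and by density. The resulting inequality $\cD_v(\Theta)\le(p-1)\cE(v)$ also holds for all maps $\Theta((x-a)/t)$, $t>0$. By Hersch's lemma one of these maps has zero mean with respect to $v^2dx$. The variances of its components add up to $1$, and $\cE(v)\le1$.
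\end{proof}

The next two lemmas lead from $\cS$ back to potentials, and from potentials to domains.

\begin{lemma}\label{realize}
Let $u\in\cS$ be smooth and positive, $\eps\in[0,1)$ and $R>0$. Assume that $q=Lu/u-1+\eps1_{B_R}$ is nonpositive. Then
\[
\lambda_2(B_\rho,q)\ge1+\gamma(u)-\eps\quad\text{for all }\rho>0,\qquad
\limsup_{\rho\to\infty}\lambda_1(B_\rho,q)\le1-\eps\int_{B_R}u^2 .
\]
\end{lemma}
\begin{proof}
The function $q$ is locally bounded. For $\psi=\phi u\in C_c^\infty(B_\rho)$, formula \eqref{gs} gives
\[
\cE(\psi)-\int q\psi^2=\cD_u(\phi)+\int(1-\eps1_{B_R})\psi^2 .
\]
The first claim follows from $\cD_u(\phi)\ge\gamma(u)(\|\psi\|_2^2-\langle\psi,u\rangle^2)$. For the second take $\phi(x)=\phi_0(x/\rho)$ with $\phi_0\in C_c^\infty(B)$, $\phi_0(0)=1$, and use \eqref{Dbound}.
\end{proof}

That small holes can imitate a potential is well known, see \cite{RT} and, for $\alpha<2$, \cite{CM}. We prove the version which we need.

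\begin{lemma}\label{holes}
Let $D$ be a ball and let $q\le0$ be continuous on $\overline D$. There are smooth connected domains $D_n\subset D$ with $\limsup\lambda_1(D_n)\le\lambda_1(D,q)$ and $\liminf\lambda_2(D_n)\ge\lambda_2(D,q)$.
\end{lemma}
\begin{proof}
Put $V=-q$ and let $K=L^{-1}$ be the Riesz potential. Let $Q_j$ be the cubes of a grid of side $1/n$ which lie in $D$, and let $x_j$ be their centres. Remove from $D$ closed balls about the points $x_j$ with Riesz capacities $n^{-d}V(x_j)$; nothing is removed if $V(x_j)=0$. The radii are $O(n^{-d/(d-\alpha)})=o(1/n)$, so for large $n$ we get a smooth connected domain $D_n$.

Let $e_j$ be the equilibrium measure of the $j$-th hole. Its mass is $n^{-d}V(x_j)$. The potential $Ke_j$ is continuous, equals $1$ on the hole, and satisfies $Ke_j(x)\le\min(1,cn^{-d}|x-x_j|^{\alpha-d})$. For $\psi\in C_c^\infty(D)$ put
\[
m_n=\sum_j\psi(x_j)e_j-\psi V\,dx,\qquad U_n=Km_n .
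\]
Then $m_n\to0$ weakly. The cubes which do not contain $x$ but have centres within distance $h$ of $x$ contribute $O(h^\alpha)$ to $U_n(x)$. Hence, uniformly on $\R^d$,
\begin{equation}\label{Un}
U_n=\sum_j\psi(x_j)1_{Q_j}Ke_j+o(1).
\end{equation}
So $U_n$ is bounded and tends to $0$ in $L^2(D)$, and $\cE(U_n)=\int U_n\,dm_n\to\int V\psi^2$. Moreover $\cE(U_n,\varphi)\to0$ for $\varphi\in C_c^\infty$, and therefore for all $\varphi\in H^s$.

Let $\psi\ge0$. By \eqref{Un} there are $\eps_n\downarrow0$ such that $\psi_n=(\psi-U_n-\eps_n)_+$ has compact support in $D_n$. We have $\psi_n\to\psi$ in $L^2$ and $\cE(\psi_n)\le\cE(\psi-U_n)\to\cE(\psi)+\int V\psi^2$. This proves the claim about $\lambda_1$.

Now let $\varphi_n\in H^s_0(D_n)$ converge to $\varphi$ weakly in $H^s$, hence strongly in $L^2$. For any $\psi\in C_c^\infty(D)$ we have $\cE(U_n,\varphi_n)=-\int V\psi\varphi_n$, so
\[
\cE(\varphi_n-\varphi)\ge-2\cE(U_n,\varphi_n-\varphi)-\cE(U_n)\longrightarrow\int V(2\psi\varphi-\psi^2).
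\]
Letting $\psi\to\varphi$ we obtain $\liminf\cE(\varphi_n)\ge\cE(\varphi)+\int V\varphi^2$. Applied along a subsequence to linear combinations of the first two eigenfunctions of $D_n$, this gives the claim about $\lambda_2$.
\end{proof}

The following lemma has no analogue for $\alpha=2$.

\begin{lemma}\label{bump}
If $v\in\cS$ has bounded support, then $\gamma(\tilde v)>\gamma(v)$ for some $\tilde v\in\cS$.
\end{lemma}
\begin{proof}
Take $0\le h\in C_c^\infty$, $h\ne0$, with support disjoint from $\supp v$. Put $v_\eps=v+\eps h$. Near $\supp h$ we have $Lv=-\nu*v\le-c$, and off $\supp h$ we have $Lh\le0$. So $\tilde v=v_\eps/\|v_\eps\|_2\in\cS$ for small $\eps>0$.

For a given $\phi$ write $I(a,b)=\frac12\iint(\phi(x)-\phi(y))^2a(x)^2b(y)^2\,dx\,dy$. The constants below do not depend on $\phi$ or $\eps$. Since $v$ and $h$ are bounded and have bounded supports,
\[
\cD_{v_\eps}(\phi)\ge\gamma(v)I(v,v)+c\eps I(v,h).
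\]
On the other hand $I(v_\eps,v_\eps)=I(v,v)+2\eps^2I(v,h)+\eps^4I(h,h)$, and the triangle inequality gives $I(v,v)+I(h,h)\le cI(v,h)$. Hence $\cD_{v_\eps}(\phi)\ge(\gamma(v)+c\eps)I(v_\eps,v_\eps)$ for small $\eps$. As $\|v_\eps\|_2\ge1$, we conclude that $\gamma(\tilde v)\ge\gamma(v)+c\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma_*=\sup_\cS\gamma$. By \eqref{easy} and Lemma \ref{upper},
\[
1<\Lambda\le1+\gamma_*\le\frac{d+\alpha}{d-\alpha}.
\]
Let $v_n\in\cS$ and $\gamma(v_n)\to\gamma_*$. Translate $v_n$ so that each half-space $\{x_i>0\}$ has measure $1/2$ for $v_n^2dx$. For $\phi=\min(1,(\pm x_i)_+/R)$ we have $\Var_{v_n}(\phi)\ge\frac12\int\phi^2v_n^2$. So by \eqref{Dbound},
\[
\int_{|x_i|>R}v_n^2\le cR^{-\alpha}/\gamma(v_n).
\]
Together with \eqref{apriori} this makes $(v_n)$ precompact in $L^2$. By upper semicontinuity every limit point is a maximizer.

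By Theorem \ref{sym} there is a radial maximizer $u$. Apply Lemma \ref{realize} with $\eps=0$ to the functions $u_{[n]}$, and use Lemma \ref{smooth}. We see that balls with smooth radial potentials give ratios arbitrarily close to $1+\gamma_*$. By Lemma \ref{holes} so do smooth connected domains with $q=0$. This proves that $\Lambda=1+\gamma_*$, and (iii). Part (iv) follows from \eqref{easy} and the compactness just shown. By Lemma \ref{bump} maximizers have unbounded support, which together with \eqref{easy} gives (ii).

It remains to show that every maximizer $v$ is radial. By Theorem \ref{sym}, after a translation $u=S_0v$ is a maximizer too. Suppose that $v$ is not radial about $0$. Then for large $R$
\[
\int_{B_R}(u-v)>0\qquad\text{and}\qquad\Lambda\int_{B_R}u^2>1,
\]
the first by the strict Cauchy--Schwarz inequality on spheres. Note that $u_{[n]}=S_0(v_{[n]})$. By Lemmas \ref{smooth} and \ref{strict} and by \eqref{apriori}, there is $\eps\in(0,1)$ such that $Lu_{[n]}\le(1-\eps1_{B_R})u_{[n]}$ for all large $n$. Applying Lemma \ref{realize} and letting $n\to\infty$ we get
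\[
\Lambda\ge\frac{\Lambda-\eps}{1-\eps\int_{B_R}u^2}>\Lambda,
\]
a contradiction.
\end{proof}

\section{Gradient estimates of eigenfunctions in the ball}

From now on $\lambda=\lambda_1(B)$, $\mu=\lambda_2(B)$, $\delta=1-r$ and $\beta=\min(\alpha,1)$. We fix
\[
\sigma\in(s,\beta),\qquad\eta=s-1+\sigma\in(\alpha-1,s).
\]
Let $G_B$ be the Green operator of the unit ball of $\R^n$. On radial functions, in the variable $t=r^2$, it factorizes as $G_B=\mathcal I\mathcal P$, where
\begin{align*}
\mathcal IF(t)&=\frac1{\Gamma(s)}\int_t^1(\tau-t)^{s-1}F(\tau)\,d\tau,\\
\mathcal PF(t)&=\frac{4^{-s}}{\Gamma(s)}\int_0^1(1-\tau)^{s-1}\tau^{n/2-1}F(t\tau)\,d\tau .
\end{align*}
Indeed, (B2) shows that $\mathcal{IP}L^{(n)}(1-t)^{s+j}=(1-t)^{s+j}$ for $j=0,1,\dots$. So the formula holds for polynomials $F$, and by approximation for all $F\ge0$.

Suppose that $F$ is continuous in $B$ and either bounded or, when $\alpha>1$, of size $O(\delta^{s-1})$. Then $\mathcal PF$ is continuous on $[0,1]$. Therefore
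\begin{equation}\label{trace}
b(G_BF)=C_0\int_BMF,\qquad\text{where}\quad b(h):=\lim_{r\uparrow1}\frac{h(r)}{(1-r^2)^s}
\end{equation}
and $C_0=C_0(n,\alpha)>0$. We normalize the functions $u_n$ of (B3) by $b(u_n)=1$, and put
\[
z=u_d(r^2),\qquad f=ru_{d+2}(r^2),\qquad w=f\theta .
\]
Thus $Lz=\lambda z$ and $Lw=\mu w$ in $B$. Primes on $z$ and $f$ denote derivatives in $r$. By (B5),
\begin{equation}\label{E}
E:=\lambda\|z\|_2^2=\mu\|w\|_2^2 .
\end{equation}

\begin{lemma}\label{regular}
We have $rz'=-\alpha M+\xi_0$ and $f'=-\alpha M+\xi_1$, where $|\xi_j|\le c\delta^\eta$. If $\alpha\ge1$, the functions $\xi_j$, extended by zero, belong to $C^\eta(\R^d)$.
\end{lemma}
\begin{proof}
Let $\lambda^{(n)}$ be the eigenvalue of $u_n$ and let $y_n=\lambda^{(n)}\mathcal Pu_n$. Then $u_n=\mathcal Iy_n$, $y_n(1)=\Gamma(1+s)$ and
\begin{equation}\label{yprime}
y_n'(t)=\frac{4^{-s}\lambda^{(n)}}{\Gamma(s)}\int_0^1(1-\tau)^{s-1}\tau^{n/2}u_n'(t\tau)\,d\tau .
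\end{equation}
By (B4) and the inequality $(1-t\tau)^{s-1}\le(1-t)^{\sigma-1}(1-\tau)^{s-\sigma}$, we get $|y_n'|\le c(1-t)^{\sigma-1}$. Hence
\begin{equation}\label{uprime}
u_n'=-s(1-t)^{s-1}+\mathcal Iy_n',\qquad|\mathcal Iy_n'|\le c(1-t)^\eta .
\end{equation}
If $\alpha\ge1$, the bound for $y_n'$ holds with exponents arbitrarily close to $0$. Then $y_n'\in L^p(0,1)$ for all finite $p$, and $\mathcal Iy_n'$ is H\"older continuous of every order less than $s$. The lemma follows from $rz'=2tu_d'$ and $f'=u_{d+2}+2tu_{d+2}'$.
\end{proof}

For radial $F$ put $\Pi F(r)=r^{1-d}\int_0^rF(\rho)\rho^{d-1}d\rho$. Then $\dv(\theta\,\Pi F)=F$ and $z'=\Pi\Delta z$. Put also $c_*=\alpha\lambda/(\mu-\lambda)$. The inequality $\omega\ge0$ in the next proof expresses the superharmonicity of the ground state, cf. \cite{DFGP}. We need in addition that $\omega$ is monotone.

\begin{lemma}\label{super}
We have $\displaystyle\int_Bf\,\big(-r\Delta z+c_*z'\big)\,dx\in[0,\infty]$.
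\end{lemma}
\begin{proof}
Let $\kappa=\lambda^{1/s}$ and $\omega=-\Delta z-\kappa z$ in $B$. Cauchy's formula in the slit plane gives, for $t>0$,
\[
\frac{t-\kappa}{t^s-\lambda}=\frac{\kappa^{1-s}}s+\int_0^\infty\Big(1-\frac{\kappa+\tau}{t+\tau}\Big)\varrho(\tau)\,d\tau,\qquad
\varrho(\tau)=\frac{\tau^s\sin\pi s}{\pi|\tau^se^{i\pi s}-\lambda|^2}.
\]
The distribution $m=\lambda z-Lz\in H^{-s}$ is nonnegative by Section 2, and it vanishes in $B$. Substituting $t=-\Delta$ we obtain, for $\varphi\in C_c^\infty(B)$,
\[
\langle\omega,\varphi\rangle=\int_0^\infty(\kappa+\tau)\,\langle(\tau-\Delta)^{-1}m,\varphi\rangle\,\varrho(\tau)\,d\tau .
\]
Each function $(\tau-\Delta)^{-1}m$ is nonnegative and subharmonic in $B$. So the radial function $\omega$ is nonnegative and subharmonic, hence nondecreasing. In particular $z$ is decreasing, and
\begin{equation}\label{Pi}
\Pi z\ge rz/d,\qquad0\le\Pi\omega\le r\omega/d .
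\end{equation}

The field $L(xz)-xLz$ is smooth in $B$ and commutes with orthogonal maps. By the Fourier transform its divergence is $\alpha Lz$. Hence $L(xz)=\lambda xz+\alpha\lambda\theta\,\Pi z$ in $B$. Pairing with $w$ gives
\[
\int_Bf\,(rz-c_*\Pi z)\,dx=0 .
\]
By \eqref{Pi} this forces $c_*\le d$, and then $r\omega-c_*\Pi\omega\ge0$. Finally,
\[
-r\Delta z+c_*z'=\kappa(rz-c_*\Pi z)+(r\omega-c_*\Pi\omega).\qedhere
\]
\end{proof}

\begin{proposition}\label{boundary}
For every $\alpha\in(0,2)$ there are $c>0$ and $r_0\in(0,1)$ such that
\[
z'(r)-f'(r)\ge c\,\delta^{s-1+\beta},\qquad r_0<r<1 .
\]
\end{proposition}
\begin{proof}
\textbf{Case 1:} $\alpha\le1$. Let $T(t)=\int_0^1(1-\tau)^{s-1}(1-t\tau)^{s-1}d\tau$. As $t\to1$ we have $T(t)\to\infty$ and $T(t)\ge c(1-t)^{\alpha-1}$. By \eqref{yprime} and \eqref{uprime}, $y_n'\sim-c_1\lambda^{(n)}T$, where $c_1=s4^{-s}/\Gamma(s)$ does not depend on $n$. Since $(1-t)^s=o(\mathcal IT)$,
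\[
\frac d{dt}\big(u_d-\sqrt t\,u_{d+2}\big)=\mathcal I(y_d'-y_{d+2}')+O((1-t)^s)\sim c_1(\mu-\lambda)\,\mathcal IT .
\]
The claim follows, because $\mathcal IT\ge c(1-t)^{s-1+\alpha}$.

\textbf{Case 2:} $\alpha>1$. Put $p=\dv w=f'+(d-1)f/r$ and $Q=rz'$. These are radial $L^2$ functions, and in $B$
\[
Lp=F_1:=\mu p,\qquad LQ=F_0:=\lambda Q+\alpha\lambda z .
\]
By Lemma \ref{regular}, $p+\alpha M$ and $Q+\alpha M$ are continuous on $\R^d$ and vanish off $B$. Since $LM=0$ in $B$, uniqueness for the Dirichlet problem gives
\[
p=-\alpha M+G_BF_1,\qquad Q=-\alpha M+G_BF_0,\qquad z=\lambda G_Bz .
\]
By the symmetry of $G_B$,
\begin{align*}
\alpha\langle M,F_1-F_0\rangle&=\langle p,F_0\rangle-\langle Q,F_1\rangle=\alpha\lambda\langle p,z\rangle-(\mu-\lambda)\langle p,Q\rangle,\\
\alpha\langle M,\lambda z\rangle&=\langle z,F_1\rangle-\langle p,\lambda z\rangle=(\mu-\lambda)\langle p,z\rangle .
\end{align*}
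Thus $N:=\langle p,z\rangle>0$. From \eqref{trace} and $b(z)=1$ we get $b(p-Q)=c_*-\langle p,Q\rangle/N$.

We integrate by parts. There are no boundary terms, because $fz'=O(\delta^{\alpha-1})$. This gives
\[
N=-\int_Bfz',\qquad\langle p,Q\rangle=-\int_Bfr\Delta z-(d-2)N .
\]
Finally, $z'-f'=-(p-Q)+\delta z'+(d-1)f/r$ and $b(\delta z')=-s$. By Lemma \ref{super},
\[
b(z'-f')=1-s+\frac1N\int_Bf\,(-r\Delta z+c_*z')\ge1-s>0.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{convex}}

Let $k$ be a large multiple of $4$. Let $Y$ be the positive multiple of
\[
\sum_{j<l}\operatorname{Re}(x_j+ix_l)^k
\]
whose mean square on $\partial B$ is $1$. It is a harmonic polynomial, invariant under permutations and sign changes of the coordinates. The flow of the field $Y(x)x$ carries $B$ to
\[
D_\eps=\{x:\ r<(1-k\eps Y(\theta))^{-1/k}\}.
\]
For fixed $k$ these domains are analytic and tend to $B$ in $C^\infty$ as $\eps\to0$. So they are uniformly convex for small $\eps$. We compute the ratio up to order $\eps^2$. In this section the constants $c$ do not depend on $k$.

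For a polynomial $Z$ let $\Phi_\eps^Z$ be the flow of $Z(x)x$, multiplied by a radial cutoff equal to $1$ on $B_3$. Let $u$ be either $z$ or $w$, and let $\lambda_u$ be its eigenvalue. Consider the form
\begin{equation}\label{forms}
\cE(\psi\circ\Phi^Z_{-\eps})-\lambda_u\|\psi\circ\Phi^Z_{-\eps}\|_2^2=a_0(\psi)+\eps a_1^Z(\psi)+\eps^2a_2^Z(\psi)+O(\eps^3).
\end{equation}
After a change of variables, the kernel of $\cE$ is multiplied by a factor which is smooth in $\eps$, uniformly in $x,y$. So \eqref{forms} is a smooth family of bounded forms on $H^s$. In $a_j^Z(u)$ the form is always the one with the eigenvalue $\lambda_u$. We omit the superscript when $Z=Y$.

We will use the elementary bound
\begin{equation}\label{ball}
\int_{B(x,\rho)}\big|1-|y|\big|^a\,dy\le c\rho^d\big(\rho+\big|1-|x|\big|\big)^a,\qquad a>-1,\quad|x|\le2,\quad\rho\le4 .
\end{equation}
Summation over dyadic $\rho$ gives
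\begin{equation}\label{finite}
\iint_{B_2\times B_2}|x-y|^2\nu(x-y)\,\big|1-|x|\big|^{s-1}\big|1-|y|\big|^{s-1}\,dx\,dy<\infty .
\end{equation}
Put $\Omega(x,y)=(\int|Y(Ox)-Y(Oy)|^2dO)^{1/2}$. The mean square of $|\nabla Y|$ on $\partial B$ is $k(2k+d-2)$. Hence for $x,y\in B_2$
\begin{equation}\label{Omega}
\big||x|^k-|y|^k\big|\le\Omega(x,y)\le c\min(1,k|x-y|)\max(|x|,|y|)^{k-1}.
\end{equation}

\begin{lemma}\label{variation}
Let $u\in\{z,w\}$ and $Q=x\cdot\nabla u$. Then $a_1(u)=0$ and
\[
a_2(u)=\cD_Q(Y)+\alpha\lambda_u\int_Br^{2k}Q\cdot u-s(k+d-\alpha)E .
\]
\end{lemma}
\begin{proof}
First let $\psi\in C_c^\infty(B_2)$, $Q=x\cdot\nabla\psi$, $A=L-\lambda_u$ and $F=A\psi$. Taylor expansion in $\eps$ gives $a_1^Z(\psi)=-2\langle F,ZQ\rangle$ and
\[
a_2(\psi)=\langle YQ,A(YQ)\rangle+\langle F,Y^2(kQ+x\cdot\nabla Q)\rangle .
\]
By \eqref{gs} the first term is $\cD_Q(Y)+\langle Y^2Q,AQ\rangle$. By scaling, $AQ=x\cdot\nabla F+\alpha F+\alpha\lambda_u\psi$. Integration by parts yields
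\[
a_2(\psi)=\cD_Q(Y)+\alpha\lambda_u\int Y^2Q\psi+\tfrac12(k+d-\alpha)\,a_1^{Y^2}(\psi).
\]
Mollifications of $u$ converge to $u$ in $H^s$. By (B4) and \eqref{ball} their gradients are bounded by $c|1-r|^{s-1}$. By \eqref{finite} and dominated convergence, the identity holds for $\psi=u$.

The functional $Z\mapsto a_1^Z(u)$ is linear and rotation invariant, so $Z$ may be replaced by its spherical mean. Thus $a_1^Y(u)=0$, and $Y^2$ may be replaced by $r^{2k}$. For $Z=r^{2k}-1$ the flow preserves $B$ and commutes with rotations. Since $u$ minimizes the Rayleigh quotient in its symmetry class, the left side of \eqref{forms} at $\psi=u$ is then nonnegative. Hence $a_1^Z(u)=0$. For $Z=1$, scaling gives $a_1^Z(u)=-\alpha E$. Therefore $a_1^{Y^2}(u)=-\alpha E$.
\end{proof}

\begin{lemma}\label{gain}
For large $k$ we have $a_2(w)-a_2(z)\ge ck^{1-\beta}$.
\end{lemma}
\begin{proof}
In Lemma \ref{variation} the last term is the same for $z$ and $w$, by \eqref{E}. The middle term tends to $0$ as $k\to\infty$. For $u=w$ we have $Q=f'x$, and $0\le|x||y|-x\cdot y\le|x-y|^2/2$. By rotation invariance, $(Y(x)-Y(y))^2$ may be replaced by $\Omega^2$, which tends to $0$ boundedly on $B\times B$. So \eqref{finite} gives $\cD_{f'x}(Y)=\cD_{rf'}(Y)+o(1)$. It follows that
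\[
a_2(w)-a_2(z)=\frac12\iint_{B\times B}\Omega(x,y)^2h_1(x)h_2(y)\nu(x-y)\,dx\,dy+o(1),
\]
where $h_1=r(z'-f')$ and $h_2=-r(z'+f')$. By Proposition \ref{boundary} and Lemma \ref{regular}, we may assume that $h_1\ge c\delta^{s-1+\beta}$ and $h_2\ge c\delta^{s-1}$ for $r>r_0$.

The region $\min(|x|,|y|)\le r_0$ contributes $o(1)$. Indeed, if $\max(|x|,|y|)\le(1+r_0)/2$ we use \eqref{Omega}. Otherwise $\nu(x-y)$ is bounded and we use dominated convergence.

In the remaining region the integrand is nonnegative. We keep only the part where $\delta(x)<1/k$, $2/k<\delta(y)<3/k$ and $|x-y|<4/k$. There $\Omega\ge c$ by \eqref{Omega}. So this part is at least $ck^{-s-\beta}k^{1-s}k^\alpha=ck^{1-\beta}$.
\end{proof}

To bound $\lambda_2(D_\eps)$ from below we must also control the change of the eigenfunction. It is governed by the vector-valued function $\ell=(L-\mu)(Yf'x)$ on $B$.

\begin{lemma}\label{loss}
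We have $\int_B\delta^\alpha|\ell|^2\le ck^{1-2\sigma}$.
\end{lemma}
\begin{proof}
In $B$ we have $(L-\mu)(f'x)=\alpha\mu w$ and $L(Mx)=0$. Put $\xi=\xi_1x$. By Lemma \ref{regular},
\[
\ell=\alpha\mu Yw-\alpha L(YMx)+\ell_*,\qquad
\ell_*(x)=\mathrm{p.v.}\!\int(Y(x)-Y(y))\,\xi(y)\,\nu(x-y)\,dy .
\]
The first term contributes $O(1/k)$ to the integral. For the second, put $\Xi=\nabla Y/(2k+d-2)$. The fields $\Xi$ and $Yx-r^2\Xi$ are harmonic. So by (B1) and (B2),
\[
|L(YMx)|=\big|L\big(\Xi\,(1-r^2)_+^s\big)\big|\le ck^s|\Xi|\quad\text{in }B .
\]
This term also contributes $O(1/k)$.

Fix $x\in B$ and write $\delta=\delta(x)$. We claim that
\begin{equation}\label{claim}
\Big(\int|\ell_*(Ox)|^2dO\Big)^{1/2}\le ck^{\alpha-\eta}(1+k\delta)^{-1-\alpha}.
\end{equation}
This suffices, since it gives $\int_B\delta^\alpha|\ell_*|^2\le ck^{\alpha-2\eta-1}=ck^{1-2\sigma}$. As $\xi(Oy)=O\xi(y)$, Minkowski's inequality lets us replace $|Y(x)-Y(y)|$ by $\Omega(x,y)$ in the estimates below.

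Consider first $|x-y|<1/k$. There $\Omega\le ck|x-y|e^{-k\delta}$. If $\alpha<1$, we use $|\xi(y)|\le c\delta(y)^\eta$, \eqref{ball} and $\eta>\alpha-1$. Dyadic summation gives the bound $ck^{\alpha-\eta}(1+k\delta)e^{-k\delta}$. If $\alpha\ge1$, we first replace $\xi(y)$ by $\xi(y)-\xi(x)$, which is allowed by the mean value property of $Y$. Since $\xi\in C^\eta$, we get the same bound.

For $y\in B$ with $|x-y|\ge1/k$ we use $\Omega\le c(e^{-k\delta}+e^{-k\delta(y)})$. By \eqref{ball},
\[
\int_{B\setminus B(x,1/k)}\delta(y)^\eta\nu(x-y)\,dy\le ck^{\alpha-\eta}(1+k\delta).
\]
This settles the case $k\delta\le1$, and in general it handles the region $\delta(y)\ge\delta/2$. On each sphere with $\delta(y)<\delta/2$, the integral of $\nu(x-y)$ is at most $c\delta^{-1-\alpha}$. So the remaining region contributes at most $c\delta^{-1-\alpha}k^{-1-\eta}$. This proves \eqref{claim}.
\end{proof}

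\begin{proof}[Proof of Theorem \ref{convex}]
The test function $z\circ\Phi^Y_{-\eps}$ and Lemma \ref{variation} give
\begin{equation}\label{l1}
\lambda_1(D_\eps)\le\lambda\big(1+\eps^2a_2(z)/E\big)+O(\eps^3).
\end{equation}

From now on the forms $a_j$ are taken with $\lambda_u=\mu$. By (B3), $\mu$ is a simple eigenvalue in the class of functions which are odd in $x_i$ and even in the other variables. Pulling the problem back to $B$, we see that $(\mu,w_i)$ continues to a smooth family of eigenpairs $(\mu_\eps,w_i+\eps\psi_i+\dots)$. By the symmetry of $Y$, the number $\mu_\eps$ does not depend on $i$. Exactly $d$ eigenvalues of $D_\eps$ are close to $\mu$, so $\lambda_2(D_\eps)=\mu_\eps$.

By symmetry and Lemma \ref{variation}, $a_1(w_i)=0$. The terms of orders $\eps$ and $\eps^2$ in the eigenvalue equation then give
\begin{gather}
a_0(\psi_i,\varphi)=-a_1(w_i,\varphi)=\langle\ell_i,\varphi\rangle,\qquad\varphi\in C_c^\infty(B),\label{psi}\\
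\lambda_2(D_\eps)=\mu\Big(1+\frac{\eps^2}E\Big[a_2(w)-\sum_ia_0(\psi_i)\Big]\Big)+O(\eps^3).\label{l2}
\end{gather}

The function $\ell_i$ contains only spherical harmonics of degrees $k\pm1$. The other components of $\psi_i$ lie in the kernel of $a_0$, and we discard them. Since the spectrum is discrete, for large $k$ we have $a_0\ge\cE/2$ on the functions in $H_0^s(B)$ of degrees $k\pm1$. Moreover, for $\varphi\in H^s_0(B)$,
\[
\cE(\varphi)\ge\int_B\varphi(x)^2\int_{B^c}\nu(x-y)\,dy\,dx\ge c\int_B\delta^{-\alpha}\varphi^2 .
\]
So we may take $\varphi=\psi_i$ in \eqref{psi}. The Cauchy--Schwarz inequality and Lemma \ref{loss} give $a_0(\psi_i)\le ck^{1-2\sigma}$.

Since $2\sigma>\alpha\ge\beta$, Lemma \ref{gain} allows us to fix $k$ so large that
\[
a_2(w)-\sum_ia_0(\psi_i)>a_2(z).
\]
By \eqref{l1} and \eqref{l2}, $\lambda_2(D_\eps)/\lambda_1(D_\eps)>\mu/\lambda$ for all sufficiently small $\eps\ne0$.
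\end{proof}

\end{document}
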